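\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{algorithm,algorithmic}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vs}{\mathbf{s}}
\newcommand{\vx}{\mathbf{x}}

\title{Welfare Maximization with Hypergraph Valuations:\\ Beyond a Single Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study combinatorial auctions with MPH-$k$ valuations, in which buyers may want arbitrarily large bundles but each complementarity involves at most $k$ items. The best known approximation factor for welfare maximization is $1/(k+1)$, and no tight factor was known for any $k\ge2$. We prove that for every fixed $k$ the optimal factor is exactly $(1-e^{-k})/k$. We attain it by rounding the configuration LP, and we match it with an integrality gap, an NP-hardness result, and an exponential communication lower bound. The rounding builds on the shared thresholds and random priorities used in edge-colored clustering, and its analysis rests on a norm from convex geometry. We then turn to buyers who arrive online, and show that the optimal prophet inequality lies between $1/(ek)$ and $1/(e(k-1))$ for every $k\ge2$. The best previous guarantee was asymptotic to $1/(4k)$.
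\end{abstract}

\section{Introduction}
Welfare maximization is the problem of dividing a set of items among buyers so that the sum of their values is as large as possible. Its difficulty depends heavily on \emph{complements}, which are items that are worth more together than apart. Complements can be encoded by a weighted hypergraph on the items, where a bundle earns the weight of every hyperedge it contains. A valuation is \emph{MPH-$k$} (maximum over positive hypergraphs) if it is the pointwise maximum of such functions with hyperedges of size at most $k$ \citep{ffiils}. In a spectrum auction, for instance, edges can join licenses for neighboring regions, and the maximum expresses a choice between frequency bands. Every normalized monotone valuation lies in some level of this hierarchy. Level one is the class XOS. Level two contains all monotone graphical valuations, and level $d+1$ contains all valuations of supermodular degree $d$.

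\textbf{Related work and open gaps.}
For $k=1$ the optimal approximation factor is $1-1/e$ \citep{ds,feige09,dns}. For general $k$, \citet{ffiils} obtained $1/(k+1)$ by sampling bundles from the configuration linear program (LP) and serving the buyers in a random order. Projective planes, when they exist, limit LP rounding to $1/(k-1+1/k)$, and hardness results for set packing rule out factors above roughly $12/k$ \citep{lst}. To our knowledge, the guarantee $1/(k+1)$ has not been improved for any $k\ge2$.

More is known in two special cases. If each buyer has a single hypergraph, \citet{abdr} obtain $1/k$. If each buyer uses at most $k$ items in total, then contention resolution schemes for hypergraph matchings apply \citep{mmz}. In that literature $(1-e^{-k})/k$ is a familiar benchmark, which \citet{mnv} recently reached for $k$-matchoids in random order. Those schemes accept or reject small requests as a whole. An MPH-$k$ buyer instead requests a large bundle made of many overlapping hyperedges, and one allocation must serve all of them.

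There is a larger gap when buyers with independent random valuations arrive online. \citet{fgl} proved a prophet inequality with ratio $1/(4k)$. This was improved to $1/(4k-2)$ by \citet{dfkl}, and for $k\ge2$ to $1/(2k+2\sqrt{k(k-1)}-1)$ by \citet{bk}; see \citet{kr} for a recent extension to budgets. For bundles of size at most $k$, the ratio $1/(k+1)$ is achievable \citep{correa}.

We address both gaps with an idea that \citet{crane} used for edge-colored clustering. In their algorithm, each color draws one independent threshold that is shared by all nodes, and conflicts are settled by global random priorities. To analyze a hyperedge, they consider each rival color only once, through a representative node, so the events that matter are independent. Here, buyers play the role of colors and items play the role of nodes.

\textbf{Our contributions for offline welfare maximization.}
Write
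\[
\rho_k=\frac{1-e^{-k}}{k}.
\]
For every fixed $k$ we give a polynomial-time $\rho_k$-approximation using demand queries (Theorem~\ref{thm:approx}). For $k=2$ this raises the factor from $1/3$ to more than $0.432$. We also prove that $\rho_k$ is the exact integrality gap, that any better constant is NP-hard to achieve, and that any better constant requires exponential communication (Theorem~\ref{thm:hard}). This settles the approximability of every level of the hierarchy.

\textbf{Our contributions for online allocation.}
For $k\ge2$ we prove a prophet inequality with ratio $1/(ek)$ (Theorem~\ref{thm:online}), which improves on \citet{bk} for every such $k$. Our main online result is that no algorithm can beat $\frac1k(1-\frac1k)^{k-1}<\frac1{e(k-1)}$, even with unlimited computation and one hypergraph per buyer (Theorem~\ref{thm:onlinehard}). This determines the leading constant. It also shows that the ratio $1/(k+1)$ for small bundles does not extend to MPH-$k$. Unlike the earlier prophet inequalities for MPH-$k$, ours is not based on static item prices.

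\section{Optimal Offline Algorithms}
\textbf{Preliminaries.}
Let $[n]=\{1,\dots,n\}$ and $z_+=\max\{z,0\}$. An instance has $n\ge2$ buyers and a set $M$ of $m$ items. A function $w\colon 2^M\to\R_{\ge0}$ is \emph{PH-$k$} if
\[
w(A)=\sum_{T\subseteq A,\ 1\le|T|\le k}w_T
\]
for some weights $w_T\ge0$. An MPH-$k$ valuation is a maximum of PH-$k$ functions, called its \emph{clauses}. Given such valuations $v_1,\dots,v_n$, we seek disjoint sets $A_1,\dots,A_n\subseteq M$ that maximize the \emph{welfare} $\sum_iv_i(A_i)$. Guarantees for randomized algorithms are in expectation.

A \emph{demand query} to $v_i$ specifies item prices and returns a bundle that maximizes value minus price. If the clauses are listed explicitly, demand queries can be answered in polynomial time, since each clause is supermodular.

\textbf{Challenges in beating $1/(k+1)$.}
Suppose a buyer rarely requests a set of $k$ items, and each of these items is almost always requested by a different rival. In a uniformly random order, she obtains the set with probability about $1/(k+1)$. It is natural to favor rare requests, but the same buyer can request one item rarely and another frequently. Priorities should therefore depend on the item, while staying correlated enough to keep hyperedges together. A second difficulty is that a rival may request different items of a hyperedge on disjoint events. The events of winning these items can then be negatively correlated, so single-item guarantees cannot simply be multiplied.

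\subsection{Technical preliminaries for rounding the configuration LP}
The configuration LP is
\begin{equation}\label{eq:lp}
\begin{aligned}
\max\quad&\textstyle\sum_{i,S}v_i(S)\,y_{i,S}\\
\text{s.t.}\quad&\textstyle\sum_Sy_{i,S}=1&&\forall i\in[n],\\
&\textstyle\sum_i\sum_{S\ni j}y_{i,S}\le1&&\forall j\in M,\\
&y_{i,S}\ge0&&\forall i\in[n],\ S\subseteq M.
\end{aligned}
\end{equation}
Its value is at least the optimal welfare. An optimal solution with polynomial support can be found in polynomial time using demand queries \citep{ns,dns}. Each buyer $i$ independently draws a bundle $S_i$ with $\prob[S_i=S]=y_{i,S}$, and we say that $i$ \emph{requests} the items of $S_i$. We write $x_{ij}=\prob[j\in S_i]$, so that $\sum_ix_{ij}\le1$.

As in \citet{ffiils}, it suffices to consider one hyperedge at a time. We allow $v_i$ to be random for later use.

\begin{observation}\label{obs:edge}
Suppose $\prob[T\subseteq A_i\mid v_i,S_i]\ge c$ whenever $T\subseteq S_i$ and $1\le|T|\le k$. Then $\E[v_i(A_i)]\ge c\,\E[v_i(S_i)]$.
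\end{observation}
To see this, choose a clause $w$ of $v_i$ with $w(S_i)=v_i(S_i)$, and take conditional expectations in $v_i(A_i)\ge\sum_{T\subseteq S_i}w_T\mathbf 1[T\subseteq A_i]$.

We calibrate priorities using a \emph{race}. Given a set $N$ of buyers and speeds $\vs\in\R_{>0}^N$, buyer $i$ finishes at time $U_i/s_i$, where the $U_i$ are independent and uniform in $[0,1]$. She finishes first with probability
\begin{equation}\label{eq:race}
P_i(\vs)=\int_0^1\prod_{b\in N\setminus\{i\}}\Big(1-u\,\frac{s_b}{s_i}\Big)_+\,du.
\end{equation}
The next definition measures the competition that a buyer faces.

\begin{definition}
For $\vr\in\R_{\ge0}^{n-1}$, let
\[
F(\vr)=\prod_l(1-r_l)_+\qquad\text{and}\qquad\|\vr\|=\Big(\int_0^\infty F(u\vr)\,du\Big)^{-1},
\]
with $\|\mathbf 0\|=0$.
\end{definition}

We use three technical lemmas, which are proved in Appendix~\ref{app:offline}. The first says that a race can realize prescribed winning probabilities.

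\begin{lemma}\label{lem:speeds}
Let $\varepsilon\in(0,1)$ and $\vx\in(0,1]^N$ be rational, with $N\neq\emptyset$ and $\sum_ix_i\le1$. In time polynomial in the input length and $1/\varepsilon$, one can compute speeds $\vs$ with $P_i(\vs)\ge(1-\varepsilon)x_i$ for all $i\in N$.
\end{lemma}

The second is a special case of a theorem of \citet{ball} on log-concave functions, which extends a theorem of \citet{busemann}. We include the classical argument for completeness.

\begin{lemma}[Busemann, Ball]\label{lem:norm}
For all $\vr,\vr'\in\R_{\ge0}^{n-1}$ we have $\|\vr+\vr'\|\le\|\vr\|+\|\vr'\|$.
\end{lemma}

The third controls the loss from stopping the integral at $u=1$.

\begin{lemma}\label{lem:trunc}
If $\vr\in\R_{\ge0}^{n-1}$, $\lambda>0$ and $\|\vr\|\le\lambda$, then
\[
\int_0^1F(u\vr)\,du\ge\frac{1-(1-\lambda/n)_+^n}{\lambda}.
\]
\end{lemma}

\subsection{The rounding algorithm}
In Algorithm~\ref{alg:offline}, each buyer draws one number $U_i$ that is shared by all items. Each item rescales these numbers by its own deterministic factors before choosing among its requesters. The algorithm never consults the valuations, and ties have probability zero.

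\begin{algorithm}[t]
\caption{Rounding with item-dependent priorities}\label{alg:offline}
\begin{algorithmic}
\STATE \textbf{Input:} a feasible solution $\{y_{i,S}\}$ of LP~\eqref{eq:lp} and $\varepsilon\in(0,1)$
\FOR{$j\in M$ with $N_j=\{i: x_{ij}>0\}$ nonempty}
\STATE Obtain speeds $(s_{ij})_{i\in N_j}$ by applying Lemma~\ref{lem:speeds} to $(x_{ij})_{i\in N_j}$
\STATE $s_{ij}\leftarrow0$ for $i\notin N_j$
\ENDFOR
\STATE For $i\in[n]$, independently draw $S_i$ and a uniform $U_i\in[0,1]$
\FOR{each requested item $j$}
\STATE Give $j$ to the requester $i$ that minimizes $x_{ij}U_i/s_{ij}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:round}
Let $y_{i,S}>0$, and let $T\subseteq S$ with $1\le|T|\le k$. Algorithm~\ref{alg:offline} satisfies
\[
\prob[T\subseteq A_i\mid S_i=S]\ \ge\ (1-\varepsilon)\,\frac{1-(1-k/n)_+^n}{k}.
\]
\end{theorem}
\begin{proof}
Every $j\in T$ has $x_{ij}>0$ and $s_{ij}>0$. Define a vector $\vr^j$, indexed by the rivals $b\ne i$, by
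\[
r^j_b=x_{ij}\,\frac{s_{bj}}{s_{ij}},
\]
and let $\vr=\sum_{j\in T}\vr^j$.

Condition on $S_i=S$ and $U_i=u$. Say that $b$ \emph{beats $i$ on $j$} if $j\in S_b$ and $x_{bj}U_b/s_{bj}\le x_{ij}u/s_{ij}$. If $x_{bj}=0$, this event has probability zero. Otherwise, since $S_b$ and $U_b$ are independent, it has probability at most
\[
x_{bj}\cdot\frac{u\,x_{ij}\,s_{bj}}{s_{ij}\,x_{bj}}=u\,r_b^j.
\]
By a union bound over $j\in T$, the probability that $b$ beats $i$ on no item of $T$ is at least $(1-ur_b)_+$. This event depends only on $(S_b,U_b)$, so these events are mutually independent over the rivals. If all of them occur, then $T\subseteq A_i$. Integrating over $u$ gives
\begin{equation}\label{eq:product}
\prob[T\subseteq A_i\mid S_i=S]\ge\int_0^1F(u\vr)\,du.
\end{equation}

It remains to bound $\|\vr\|$. For $j\in T$, a change of variables and Eq.~\eqref{eq:race} give
\[
\int_0^\infty F(u\vr^j)\,du=\frac1{x_{ij}}\int_0^\infty\prod_{b\ne i}\Big(1-u\,\frac{s_{bj}}{s_{ij}}\Big)_+du\ \ge\ \frac{P_i\big((s_{bj})_{b\in N_j}\big)}{x_{ij}}\ \ge\ 1-\varepsilon.
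\]
Thus $\|\vr^j\|\le1/(1-\varepsilon)$, and Lemma~\ref{lem:norm} gives $\|\vr\|\le\lambda$ for $\lambda=k/(1-\varepsilon)$. By Lemma~\ref{lem:trunc} and $\lambda\ge k$, the right side of~\eqref{eq:product} is at least $\big(1-(1-k/n)_+^n\big)/\lambda$, as claimed.
\end{proof}

\begin{theorem}\label{thm:approx}
For every fixed $k\ge1$, welfare maximization with MPH-$k$ valuations admits a randomized polynomial-time $\rho_k$-approximation using demand queries. The guarantee holds relative to the value of LP~\eqref{eq:lp}.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:offline} on an optimal LP solution with $\varepsilon=3^{-k}/(4n)$. We have
\[
(1-k/n)_+^n\le e^{-k-k^2/(2n)}\le e^{-k}\Big(1-\frac1{4n}\Big)\le e^{-k}-\varepsilon.
\]
The bound in Theorem~\ref{thm:round} is therefore at least $\big(1-(1-k/n)_+^n-\varepsilon\big)/k\ge\rho_k$. Observation~\ref{obs:edge} completes the proof.
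\end{proof}
If $k$ is part of the input, Theorem~\ref{thm:round} still gives a $(1-\varepsilon)\rho_k$-approximation in time polynomial in the input length and $1/\varepsilon$.

\textbf{Comparison with prior rounding schemes.}
Setting $s_{ij}=x_{ij}$ turns Algorithm~\ref{alg:offline} into the random-order algorithm of \citet{ffiils}. For $k=1$ and $\varepsilon\to0$, Theorem~\ref{thm:round} recovers the factor $1-(1-1/n)^n$ of \citet{feige09}. Shared random clocks go back to the rounding of \citet{kt}, and \citet{ma} lets each item view such clocks on its own time scale in an order fulfillment problem. The new step is to calibrate the time scales by a race with uniform clocks. Up to the factor $1-\varepsilon$, this places the competition on every item in the unit ball of one norm. The triangle inequality then handles all hyperedges at once, however each rival correlates her requests.

\subsection{Matching hardness results}
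We adapt the reductions used for XOS valuations \citep{nisan,dns} by raising their additive clauses to the $k$th power. For $B\subseteq M$ with $|B|=m/n$, let
\[
w_B(A)=\Big(\frac{|A\cap B|}{|B|}\Big)^k.
\]
Expanding the power shows that $w_B$ is PH-$k$. The following lemma is common to all three hardness results.

\begin{lemma}\label{lem:cover}
Let $\delta\ge0$. Suppose that $B_1,\dots,B_n\subseteq M$ have size $m/n$ and that
\begin{equation}\label{eq:cover}
\Big|\bigcup_{i\in I}B_i\Big|\le\big(1-(1-1/n)^{|I|}+\delta\big)\,m\qquad\text{for all }I\subseteq[n].
\end{equation}
Then every allocation satisfies $\sum_iw_{B_i}(A_i)\le n(\rho_k+k\delta+1/n)$.
\end{lemma}
\begin{proof}
Let $f_i=|A_i\cap B_i|/|B_i|$, and reorder the buyers so that $1\ge f_1\ge\dots\ge f_n$. Let $g_i=(1-1/n)^{i-1}$, so that $\sum_{i\le\ell}g_i=n(1-(1-1/n)^\ell)$. Since the $A_i$ are disjoint, \eqref{eq:cover} gives $\sum_{i\le\ell}(f_i-g_i)\le\delta n$ for every $\ell$. The numbers $c_i=kf_i^{k-1}$ (with $0^0=1$) are nonincreasing and lie in $[0,k]$. Set $c_{n+1}=0$. Convexity of $z\mapsto z^k$ and summation by parts give
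\[
\sum_i(f_i^k-g_i^k)\le\sum_ic_i(f_i-g_i)=\sum_{\ell=1}^n(c_\ell-c_{\ell+1})\sum_{i\le\ell}(f_i-g_i)\le k\delta n.
\]
Finally, $\sum_ig_i^k\le\sum_{i=0}^{n-1}e^{-ki/n}\le1+n\int_0^1e^{-ku}\,du=1+n\rho_k$.
\end{proof}

\begin{theorem}\label{thm:hard}
Fix $k\ge1$ and $\eta>0$. The following hold for MPH-$k$ valuations.
\begin{enumerate}
\item[(a)] In some instance, the optimal welfare is at most $\rho_k+\eta$ times the value of LP~\eqref{eq:lp}.
\item[(b)] It is NP-hard to achieve the factor $\rho_k+\eta$, even if all buyers have the same explicitly listed valuation.
\item[(c)] For some constant number of buyers, every randomized protocol that achieves the factor $\rho_k+\eta$ communicates $2^{\Omega(m)}$ bits.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\delta=\eta/(4k)$. For $n\ge4/\eta$, the bound of Lemma~\ref{lem:cover} is at most $n(\rho_k+\eta/2)$. Given an allocation, we always apply that lemma to sets $B_i$ whose clauses attain the values $v_i(A_i)$.

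\medskip\noindent\textbf{Part (a).}
Let $M=[n]^n$, $B_i^a=\{z\in M:z_i=a\}$, and $v_i=\max_{a\in[n]}w_{B_i^a}$. Setting $y_{i,B_i^a}=1/n$ gives a feasible LP solution of value $n$. Every choice of one clause per buyer satisfies~\eqref{eq:cover}, so the claim follows for large $n$.

\medskip\noindent\textbf{Part (b).}
We use the theorem of \citet{feige98} on maximum coverage, in the form stated by \citet[Section~2]{kpv}. For every $\delta>0$, given an integer $n$ and a family $\mathcal B$ of equal-sized subsets of $M$, it is NP-hard to distinguish between two cases:
\begin{itemize}
\item some $n$ sets of $\mathcal B$ partition $M$;
\item for every $\ell\le n$, any $\ell$ sets of $\mathcal B$ cover at most $(1-(1-1/n)^\ell+\delta)m$ elements.
\end{itemize}
We may assume that the sets have size $m/n$, since otherwise the first case is impossible. We may also assume that $n$ exceeds any given constant, since otherwise exhaustive search takes polynomial time. Give $n$ buyers the valuation $\max_{B\in\mathcal B}w_B$, which has polynomial size for fixed $k$. In the first case the optimal welfare is $n$. In the second case any $n$ sets, with or without repetitions, satisfy~\eqref{eq:cover}. The optimal welfare is then at most $n(\rho_k+\eta/2)$.

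\medskip\noindent\textbf{Part (c).}
Fix $n\ge\max\{2,4/\eta\}$. For large $q$, let $M=[q]\times[n]$ and $t=\lfloor e^{\delta^2q/n}\rfloor-1$. Draw independent uniform permutations $\pi_{a,h}$ of $[n]$ for $a\in[t]$ and $h\in[q]$, and set
\[
B_i^a=\{(h,\pi_{a,h}(i)):h\in[q]\}.
\]
For each $a$, the sets $B_1^a,\dots,B_n^a$ partition $M$ into equal parts. Now fix $I\subseteq[n]$ and distinct indices $(a_i)_{i\in I}$. The fractions of the rows $\{h\}\times[n]$ covered by $\bigcup_{i\in I}B_i^{a_i}$ are independent, and each has mean $1-(1-1/n)^{|I|}$. By Hoeffding's inequality, the bound in~\eqref{eq:cover} fails for this choice with probability at most $e^{-2\delta^2q}$. There are at most $(t+1)^n\le e^{\delta^2q}$ choices, so we can fix permutations for which it never fails.

Suppose buyer $i$ holds a nonempty set $X_i\subseteq[t]$, and let $v_i=\max_{a\in X_i}w_{B_i^a}$. If the $X_i$ have a common element, the optimal welfare is $n$. If they are pairwise disjoint, it is at most $n(\rho_k+\eta/2)$. For fixed $n$, distinguishing these cases with bounded error requires $\Omega(t)$ bits \citep{ams}. In the first case, a $(\rho_k+\eta)$-approximation has welfare above $n(\rho_k+\eta/2)$ with probability at least $\eta/2$, because welfare never exceeds $n$. The buyers can therefore distinguish the cases by running it $O(1/\eta)$ times and announcing their values, which take $O(\log m)$ bits each. Since $t=2^{\Omega(m)}$, the claim follows.
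\end{proof}

\section{Online Allocation}
We now suppose that the valuations are drawn independently from known distributions. Buyers arrive in an order that is fixed before any randomness is drawn, and the algorithm need not know this order. When buyer $i$ arrives, the algorithm sees $v_i$ and irrevocably gives her a set $A_i$ of unallocated items. It is \emph{$c$-competitive} if its expected welfare is at least $c\,\E[\mathrm{OPT}]$, where $\mathrm{OPT}$ is the optimal welfare in hindsight. In this section $k\ge2$, and we place no restriction on running time.

\subsection{A threshold algorithm}
We generate requests in the standard way. Fix a rule that selects an optimal allocation for each valuation profile. When $i$ arrives, draw fresh valuations for all other buyers, and let $S_i$ be the bundle that this rule gives to $i$. The pairs $(v_i,S_i)$ are independent, and each is distributed as the valuation and bundle of $i$ in the hindsight optimum. Hence $x_{ij}=\prob[j\in S_i]$ satisfies $\sum_ix_{ij}\le1$, and $\sum_i\E[v_i(S_i)]=\E[\mathrm{OPT}]$.

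Algorithm~\ref{alg:online} compares one random threshold per buyer with a deterministic \emph{level} $p_j$ for each item. The levels rise to compensate for the chance that an item is already gone.

\begin{algorithm}[t]
\caption{$1/(ek)$-competitive online allocation}\label{alg:online}
\begin{algorithmic}
\STATE $p_0\leftarrow e^{-1/k}/k$; for $j\in M$, $p_j\leftarrow p_0$
\FOR{each arriving buyer $i$}
\STATE Draw $S_i$ and an independent uniform threshold $U_i\in[0,1]$
\STATE Say that $i$ \emph{wants} $j$ if $j\in S_i$ and $U_i<p_j$
\STATE Give $i$ every unallocated item that she wants
\STATE For all $j\in M$, $p_j\leftarrow p_j\,(1-p_j)^{-x_{ij}}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:levels}
Throughout Algorithm~\ref{alg:online}, every level is at most $1/k$.
\end{lemma}
The proof is a calculation, which we give in Appendix~\ref{app:online}.

\begin{theorem}\label{thm:online}
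Algorithm~\ref{alg:online} is $1/(ek)$-competitive for MPH-$k$ valuations.
\end{theorem}
\begin{proof}
Number the buyers in order of arrival, and let $p_{bj}$ be the level of $j$ when $b$ arrives. These numbers are deterministic. Fix $i$, condition on $(v_i,S_i)$, and let $T\subseteq S_i$ with $1\le|T|\le k$.

Consider a buyer $b<i$. If $S_b$ meets $T$, let her \emph{representative} be the item $j\in S_b\cap T$ with the largest $p_{bj}$, with ties broken by a fixed rule. As in \citet{crane}, $b$ wants some item of $T$ exactly when she wants her representative. Let $q_j$ be the probability that her representative is $j$. Then $q_j\le x_{bj}$ and $\sum_{j\in T}q_j\le1$. By the weighted AM--GM inequality, the probability that $b$ wants no item of $T$ is
\[
\Big(1-\sum_{j\in T}q_j\Big)+\sum_{j\in T}q_j(1-p_{bj})\ \ge\ \prod_{j\in T}(1-p_{bj})^{q_j}\ \ge\ \prod_{j\in T}(1-p_{bj})^{x_{bj}}.
\]
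These events are independent over $b$, and the update rule gives $\prod_{b<i}(1-p_{bj})^{x_{bj}}=p_0/p_{ij}$. Independently of them, $i$ wants all of $T$ with probability $\min_{j\in T}p_{ij}$. Canceling this minimum against one factor and applying Lemma~\ref{lem:levels} to the others, we get
\[
\prob[T\subseteq A_i\mid v_i,S_i]\ \ge\ \Big(\min_{j\in T}p_{ij}\Big)\prod_{j\in T}\frac{p_0}{p_{ij}}\ \ge\ p_0\,(kp_0)^{|T|-1}=\frac{e^{-|T|/k}}{k}\ \ge\ \frac1{ek}.
\]
Observation~\ref{obs:edge} completes the proof.
\end{proof}

With all levels fixed at $1/(k+1)$, the same argument gives $k^k/(k+1)^{k+1}$. This is the constant that \citet{fsz} obtained for intersections of $k$ matroids. In that setting the factor $e$ was recently removed \citep{mnv}. We show next that it cannot be removed for MPH-$k$ valuations.

\subsection{A limit for all online algorithms}
In our construction, each buyer has her own block of items, which is valuable only together with a few random items from earlier blocks. In hindsight, almost all of this value can be collected. An online algorithm that gives every buyer a fraction $z$ of her own block collects about a fraction $z(1-z)^{k-1}$. To keep the algorithm from gaining by varying $z$ over time, we sample the earlier items at many time scales. At most scales, the averages of a bounded sequence over adjacent intervals are close. This fact is also the basis of selective prediction \citep{drucker,qv}.

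\begin{theorem}\label{thm:onlinehard}
Let $\beta_k=\frac1k(1-\frac1k)^{k-1}$ and $\eta>0$. No online algorithm is $(\beta_k+\eta)$-competitive, even if all valuations are PH-$k$ and the arrival order is known.
\end{theorem}
\begin{proof}
Let $D,q,Q$ be positive integers. The buyers are the $2^D$ leaves of a complete binary tree, and they arrive from left to right. The items form disjoint blocks $M_i$ of size $Q$, one for each buyer. For an internal node $\nu$, let $L_\nu$ and $R_\nu$ be the sets of leaves below its left and right children, and let $h_\nu=|L_\nu|=|R_\nu|$. A \emph{test} is a pair $(\nu,i)$ with $i\in R_\nu$. The number of tests is $K=\sum_\nu h_\nu=D2^{D-1}$.

For each test $(\nu,i)$, draw $q$ items uniformly from $\bigcup_{b\in L_\nu}M_b$. All draws are independent and with replacement. Let $Y_{\nu,i}(A)$ be the fraction of these $q$ draws that lie in $A$, and define
\[
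v_i(A)=\frac{|A\cap M_i|}{Q}\sum_{\nu:\,i\in R_\nu}Y_{\nu,i}(A)^{k-1}.
\]
Expanding the products shows that $v_i$ is PH-$k$, and the valuations are independent. We reveal the draws of buyer $i$ when she arrives, which can only help the algorithm.

\medskip\noindent\textbf{Step 1: The hindsight optimum.}
All $Kq$ draws are distinct with probability at least $1-(Kq)^2/Q$. In that event, give each drawn item to the buyer who drew it, and give the rest of $M_i$ to $i$. Each test contributes at least $1-Kq/Q$. Thus $\E[\mathrm{OPT}]\ge(1-o(1))K$ as $Q\to\infty$ with $D$ and $q$ fixed.

\medskip\noindent\textbf{Step 2: Reducing to block averages.}
Fix an online algorithm, and let $z_i=|A_i\cap M_i|/Q$. Let $z_\nu^L$ and $z_\nu^R$ be the averages of $z_i$ over $L_\nu$ and $R_\nu$. For a test $(\nu,i)$, let $Z$ be the fraction of its draws that lie outside $\bigcup_{b\in L_\nu}(A_b\cap M_b)$. Then $Y_{\nu,i}(A_i)\le Z$. Every buyer in $L_\nu$ precedes $i$. So, conditioned on the history before $i$ arrives, $Z$ is an average of $q$ independent Bernoulli variables with mean $1-z_\nu^L$. Hence $\E|Z-(1-z_\nu^L)|\le1/\sqrt q$. The contribution of the test is at most
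\[
z_iZ^{k-1}\le z_i(1-z_\nu^L)^{k-1}+k\,|Z-(1-z_\nu^L)|.
\]
Since $\max_{z\in[0,1]}z(1-z)^{k-1}=\beta_k$, we also have $z_\nu^R(1-z_\nu^L)^{k-1}\le\beta_k+|z_\nu^R-z_\nu^L|$. Summing over all tests gives
\begin{equation}\label{eq:tests}
\E\Big[\sum_iv_i(A_i)\Big]\le K\beta_k+\frac{Kk}{\sqrt q}+\E\Big[\sum_\nu h_\nu\,|z_\nu^R-z_\nu^L|\Big].
\end{equation}

\medskip\noindent\textbf{Step 3: Adjacent averages are close.}
For every internal node $\nu$,
\[
\frac{h_\nu}{2}\,(z_\nu^R-z_\nu^L)^2=h_\nu(z_\nu^L)^2+h_\nu(z_\nu^R)^2-2h_\nu\Big(\frac{z_\nu^L+z_\nu^R}{2}\Big)^2.
\]
Let $\bar z$ be the average of all $z_i$. Summed over the tree, the right side telescopes to
\[
\sum_iz_i^2-2^D\bar z^2\le2^D(\bar z-\bar z^2)\le2^{D-2}.
\]
Therefore $\sum_\nu h_\nu(z_\nu^R-z_\nu^L)^2\le K/D$ in every outcome. By the Cauchy--Schwarz inequality, the last term of~\eqref{eq:tests} is at most $K/\sqrt D$.

The expected online welfare is thus at most $K(\beta_k+k/\sqrt q+1/\sqrt D)$. Taking $D$ and $q$ large, and then $Q$ large, proves the theorem.
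\end{proof}

Since $\beta_k=(1-1/k)^k/(k-1)<1/(e(k-1))$, the reciprocal of the optimal competitive ratio lies between $e(k-1)$ and $ek$.

\section{Conclusions}
We have shown that $(1-e^{-k})/k$ is the optimal approximation factor for welfare maximization with MPH-$k$ valuations, and that the optimal prophet inequality has ratio $1/(ek+O(1))$. Both algorithms resolve contention with a single random number per buyer. We have not determined the exact online ratio for any fixed $k\ge2$; for $k=2$ it lies between $1/(2e)$ and $1/4$. It also remains open whether static item prices can attain the leading constant $e$.

\appendix

\section{Offline Rounding Proofs}\label{app:offline}

\begin{proof}[Proof of Lemma~\ref{lem:speeds}]
Scaling $\vx$ up only strengthens the claim, so assume $\sum_ix_i=1$. We proceed as in an ascending auction. Start with $\vs=\vx$. While some $i$ has $P_i(\vs)<(1-\varepsilon)x_i$, multiply $s_i$ by $1+\varepsilon$. If the procedure stops, its output has the required property.

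By a change of variables in Eq.~\eqref{eq:race},
\[
\frac{P_i(\vs)}{s_i}=\int_0^{1/s_i}\prod_{b\ne i}(1-s_bu)_+\,du,
\]
which is nonincreasing in $s_i$. Immediately after an update of $s_i$, we therefore have $P_i(\vs)<(1+\varepsilon)(1-\varepsilon)x_i<x_i$. Updates of other speeds cannot increase $P_i$. Thus, once $i$ has been updated, $P_i(\vs)<x_i$ holds from then on.

At any time $\sum_iP_i(\vs)=1=\sum_ix_i$, so some buyer $b$ has $P_b(\vs)\ge x_b$. This buyer has never been updated, so $s_b=x_b\le1$. For $i\ne b$,
\[
x_b\le P_b(\vs)\le\prob[U_b/s_b\le1/s_i]\le s_b/s_i=x_b/s_i,
\]
which gives $s_i\le1$. Hence each $i$ is updated at most $\ln(1/x_i)/\ln(1+\varepsilon)$ times, and all speeds have polynomial bit length. Each $P_i(\vs)$ is the integral of a rational polynomial of degree less than $|N|$ over the interval $[0,s_i/\max_{l\in N}s_l]$, so it can be computed exactly in polynomial time.
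\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
We may assume that both vectors are nonzero. Let
\[
f(u)=F(u\vr),\qquad g(u)=F(u\vr'),\qquad h(u)=F(u(\vr+\vr')).
\]
The integrals $A=\int_0^\infty f$ and $B=\int_0^\infty g$ are positive and finite. For $z\in(0,1)$, define $a=a(z)$ and $b=b(z)$ by $\int_0^af=zA$ and $\int_0^bg=zB$. Since $f$ and $g$ are continuous and nonincreasing, $f(a)$ and $g(b)$ are positive, and $a$ and $b$ have continuous derivatives $\dot a=A/f(a)$ and $\dot b=B/g(b)$.

Set $\theta=b/(a+b)$ and $c=ab/(a+b)$, so that $c=\theta a=(1-\theta)b$. In each coordinate $l$, the weighted AM--GM inequality gives
\[
1-c(r_l+r'_l)=\theta(1-ar_l)+(1-\theta)(1-br'_l)\ge(1-ar_l)^\theta(1-br'_l)^{1-\theta}>0.
\]
Multiplying over $l$ yields $h(c)\ge f(a)^\theta g(b)^{1-\theta}$. The same inequality gives
\[
\dot c=\theta^2\dot a+(1-\theta)^2\dot b\ge\Big(\frac{\theta A}{f(a)}\Big)^\theta\Big(\frac{(1-\theta)B}{g(b)}\Big)^{1-\theta}.
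\]
A weighted geometric mean is at least the corresponding harmonic mean, so
\[
h(c)\,\dot c\ge(\theta A)^\theta\big((1-\theta)B\big)^{1-\theta}\ge\Big(\frac{\theta}{\theta A}+\frac{1-\theta}{(1-\theta)B}\Big)^{-1}=\Big(\frac1A+\frac1B\Big)^{-1}.
\]
Since $c$ is increasing in $z$, we conclude that $\int_0^\infty h\ge\int_0^1h(c)\,\dot c\,dz\ge(1/A+1/B)^{-1}$. Taking reciprocals proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
Let $h(u)=F(u\vr)$ and $g(u)=(1-\lambda u/n)_+^{n-1}$. Then
\[
\int_0^\infty g=\frac1\lambda\le\int_0^\infty h\qquad\text{and}\qquad\int_0^1g=\frac{1-(1-\lambda/n)_+^n}{\lambda}.
\]
If $h\ge g$ on $[0,1]$, we are done. Otherwise, choose $u_0\in(0,1]$ with $h(u_0)<g(u_0)$.

We claim that $h(u)\le g(u)$ for all $u>u_0$. Suppose that $h(u)>g(u)$ for some such $u$. On $[0,u]$, the function $\phi=h^{1/(n-1)}$ is a geometric mean of positive affine functions, so it is concave. We have $\phi(0)=1$ and $\phi(u)\ge1-\lambda u/n$, and hence $\phi(u_0)\ge1-\lambda u_0/n$. This implies $h(u_0)\ge g(u_0)$, a contradiction.

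In particular, $h\le g$ on $[1,\infty)$. Therefore
\[
\int_0^1h=\int_0^\infty h-\int_1^\infty h\ \ge\ \int_0^\infty g-\int_1^\infty g=\int_0^1g.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:levels}}\label{app:online}
\begin{proof}
Let $\lambda=1/k\le1/2$ and $\Lambda(p)=-\ln(1-p)$. Multiplying power series gives
\[
\frac{\Lambda(p)}{p}\Big(1-\frac p2-\frac{p^2}6\Big)=1-\frac{p^2}{12}+\sum_{d\ge4}\Big(\frac1{d+1}-\frac1{2d}-\frac1{6(d-1)}\Big)p^d.
\]
Each coefficient in the sum is at most $1/(2d+2)\le1/10$. For $0<p\le1/2$, the sum is therefore at most $p^4/5\le p^2/20$, and the right side is at most $1$. It follows that $1/\Lambda(p)\ge1/p-1/2-p/6$ on this range. Since $p_0=\lambda e^{-\lambda}$,
\begin{equation}\label{eq:budget}
\int_{p_0}^\lambda\frac{dp}{p\,\Lambda(p)}\ \ge\ \frac{e^\lambda-1}{\lambda}-\frac\lambda2-\frac{\lambda(1-e^{-\lambda})}{6}\ \ge\ \Big(1+\frac\lambda2+\frac{\lambda^2}6\Big)-\frac\lambda2-\frac{\lambda^2}6=1.
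\end{equation}

Suppose that the update after buyer $i$ moves the level of item $j$ from $p\le\lambda$ to $p'$. Then $\ln(p'/p)=x_{ij}\Lambda(p)$. Since $\Lambda$ is increasing,
\[
\int_p^{\min\{p',\lambda\}}\frac{du}{u\,\Lambda(u)}\le\frac{\ln(\min\{p',\lambda\}/p)}{\Lambda(p)}\le x_{ij},
\]
and the last inequality is strict if $p'>\lambda$. If the level ever exceeded $\lambda$, we could sum these bounds up to and including the first such update. The integral in~\eqref{eq:budget} would then be strictly less than $\sum_ix_{ij}\le1$, a contradiction.
\end{proof}

\end{document}
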